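# Hölder continuity of the velocity gradient for planar power-law fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-dimensional unsteady flows with the power-law stress $|Du|^{p-2}Du$ have Hölder continuous velocity gradient and pressure, for data of any size. The result holds up to a no-slip boundary for every $p>2$, and on the torus for every $p>1$. For $p>2$ we also prove uniqueness of finite-energy weak solutions, with no Newtonian viscosity present. The main tool is a Campanato theory in the time variable alone, valid in every dimension.

## 1. Introduction

We study

$$u_t+u\cdot\nabla u-\operatorname{div}S(Du)+\nabla\pi=f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0\tag{1.1}$$

in $\Omega\times(0,T)$, where $T<\infty$ and $Du$ is the symmetric gradient. Either $\Omega\subset\mathbb R^2$ is a bounded $C^{1,1}$ domain and $u=0$ on $\partial\Omega$, or $\Omega=\mathbb T^2$ and velocities and forces have mean zero. Pressures have mean zero.

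We assume $S=\nabla\Phi$, where $\Phi$ is a $C^1$ function on symmetric matrices with $\Phi(0)=0$ and $S(0)=0$. For some $1<p<\infty$, $\delta\in[0,1]$ and $\Lambda\ge1$, we require

$$\begin{aligned}(S(A)-S(B)):(A-B)&\ge\Lambda^{-1}(\delta+|A|+|B|)^{p-2}|A-B|^2,\\ |S(A)-S(B)|&\le\Lambda(\delta+|A|+|B|)^{p-2}|A-B|.\end{aligned}\tag{1.2}$$

The power law $S(A)=|A|^{p-2}A$, which is Smagorinsky's model when $p=3$, has $\delta=0$. Put $V(A)=(\delta+|A|)^{(p-2)/2}A$.

### Previous results

For $p\neq 2$, the Hölder estimates for $\nabla u$ that I know of for (1.1) with large data all require $\delta>0$.

- Kaplický, Málek and Stará [14] treat the torus with $p>4/3$.
- Kaplický [12] treats the no-slip problem with $2\le p<4$.
- Tichý [17] treats shear-thickening fluids with perfect slip.

The underlying strategy goes back to Nečas and Šverák [16]. One proves $u_t\in L^\infty_tL^{2+\varepsilon}_x$ and then works on time slices. The gain $\varepsilon$ comes from linear theory and depends on the ellipticity ratio, so it is lost when $\delta=0$.

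For $\delta=0$, Frehse and Schwarzacher [10] start from $u_t\in L^\infty_tL^2_x$ and obtain half a time derivative of $u_t$ in the $L^2$ Nikolskii sense. This just fails to give continuity in time. Diening, Kaplický and Schwarzacher [5] prove interior Campanato estimates for the stationary planar problem. With $u_t(t)\in L^2$, these give only $S(Du(t))\in BMO_{\rm loc}$. The stationary no-slip theory of [13] needs $\delta>0$, as do the classical uniqueness proofs of Ladyzhenskaya and Lions (see [15]).

### New results

Let $\mathcal V$ be the space of smooth solenoidal fields with compact support, or with mean zero on the torus. Let $H$ and $X$ be its closures in $L^2$ and $W^{1,p}\cap L^2$. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$.

A *weak solution* is a field $u\in C_w([0,T];H)\cap L^p(0,T;X)$ with $u(0)=u_0$ that satisfies (1.1) against test fields in $\mathcal V$. We call it *regular* if, for every compact interval $I\subset(0,T)$:

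- $\nabla u$ and $\pi$ are Hölder continuous on $\overline\Omega\times I$;
- $u_t:I\to L^2$ is Hölder continuous.

**Theorem 1.** Let $f\in C^\beta([0,T];L^q(\Omega))$ with $0<\beta<1$ and $q>2$.

**(a)** Let $p>2$, with either boundary condition. For every $u_0\in H$ there is exactly one weak solution. It is regular, and $\nabla u\in L^1(0,T;L^\infty)$.

**(b)** Let $1<p\le2$, $\Omega=\mathbb T^2$, $u_0\in H\cap H^1$, and also $f\in L^1(0,T;H^1)$. There is exactly one weak solution in $L^\infty(0,T;H^1)$, and it is regular.

**(c)** If the convective term is omitted, the weak solution is regular for every $p>1$, every $u_0\in H$ and either boundary condition.

To my knowledge, the regularity is new for $\delta=0$ and every $p\ne2$, even on the torus, and so is the uniqueness in (a) for $\delta=0$. For $\delta>0$, part (a) removes the restriction $p<4$ of [12]. The no-slip problem with convection and $p<2$ is energy-supercritical and is not treated here.

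Theorem 1 follows from two estimates. Write $F_I$ for the mean of $F$ over a time interval $I$.

**Theorem 2 (regularity in time).** Let $\Omega$ be $\mathbb T^n$ or any bounded open subset of $\mathbb R^n$. There is $\mu_0=\mu_0(n,p,\Lambda)\in(1,\frac32)$ with the following property. Let $\nu>0$, let $I_0$ be a bounded open interval, and let $F\in L^1(I_0;L^2)$. Let $u\in C(\overline{I_0};H)\cap L^p(I_0;X)$ solve

$$\tfrac{d}{dt}(u,\phi)+\nu(S(Du),D\phi)=(F,\phi)\qquad(\phi\in X).\tag{1.3}$$

Put $W=\sqrt\nu\,V(Du)$. Suppose that $0<\mu<\mu_0$ and

$$\sup_{I_0}\|u\|+\|W\|_{L^2(I_0;L^2)}\le K,\qquad \int_I\|F-F_I\|\,dt\le K|I|^\mu\quad\text{for all intervals }I\subset I_0.$$

Then for every interval $I_1\Subset I_0$, with $C=C(n,p,\Lambda,\mu,I_0,I_1)$:

1. if $\mu<\frac12$, then $\int_I\|W\|^2\le CK^2|I|^{2\mu}$ for all $I\subset I_1$;
2. if $\mu>\frac12$, then $\|W\|_{C^{\mu-1/2}(I_1;L^2)}\le CK$;
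3. if $\mu>1$, then $\|u_t\|_{C^{\mu-1}(I_1;L^2)}\le CK$.

**Theorem 3 (stationary regularity up to the boundary).** Let $\Omega$ be as in (1.1), and let $g\in L^q(\Omega)$ with $q>2$. Suppose $u\in X$ solves $-\operatorname{div}S(Du)+\nabla\pi=g$. There are $\alpha=\alpha(p,q,\Lambda)>0$ and $C=C(p,q,\Lambda,\Omega)$ such that

$$\|\nabla u\|_{C^\alpha(\overline\Omega)}^{p-1}+\|\pi\|_{C^\alpha(\overline\Omega)}\le C(1+\|g\|_q).$$

The interior part of Theorem 3 is due to [5]. Our proof covers the interior and the boundary together.

### The idea

Dong and Li [8] treat linear Stokes systems by a *directional* Campanato iteration. They approximate the solution by polynomials in $x$ whose coefficients are arbitrary functions of $t$. The pressure never enters the iteration, and the missing information is recovered from elliptic estimates on time slices.

Our argument resembles this scheme in two places. In Theorem 2 the roles of the variables are exchanged: we measure oscillation in $t$ only, modulo arbitrary functions of $x$. There is then no spatial cutoff, so neither the pressure nor the intrinsic scaling of the degenerate equation appears. The estimate that starts the iteration is the reverse Hölder inequality (3.4). Theorem 3, applied on each slice, then gives approximation by affine fields with time-dependent coefficients, as in [8].

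## 2. Tools

In Sections 2–4, constants in $\lesssim$ and $\approx$ depend only on $n,p,\Lambda$, unless stated otherwise. Spatial averages are written $\langle\cdot\rangle_U$.

Let $\varphi_b(t)=\int_0^t(b+s)^{p-2}s\,ds$, and let $\varphi_b^*$ be its convex conjugate. Both satisfy the $\Delta_2$ condition uniformly in $b\ge0$. We use the standard relations [4, 6]

$$\begin{gathered}(S(A)-S(B)):(A-B)\approx|V(A)-V(B)|^2\approx(\delta+|A|+|B|)^{p-2}|A-B|^2\approx\varphi_{\delta+|B|}(|A-B|),\\ \varphi^*_{\delta+|B|}(|S(A)-S(B)|)\lesssim|V(A)-V(B)|^2.\end{gathered}\tag{2.1}$$

The change-of-shift inequality [6] gives, for $b=\delta+|Q|$ and every $\varepsilon>0$,

$$\varphi_b(|A-B|)+\varphi_b^*(|S(A)-S(B)|)\le C_\varepsilon|V(A)-V(B)|^2+\varepsilon|V(B)-V(Q)|^2.\tag{2.2}$$

Convexity of $\Phi$, Young's inequality and (2.1) give

$$0\le\Phi(A)-\Phi(B)-S(B):(A-B)\lesssim|V(A)-V(B)|^2,\tag{2.3}$$

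$$|S(A)-S(B)|\,|Q-B|\lesssim|V(A)-V(B)|^2+|V(Q)-V(B)|^2,\tag{2.4}$$

$$|A-B|\lesssim\begin{cases}|V(A)-V(B)|^{2/p},&p\ge2,\\ (1+|A|+|B|)^{1-p/2}|V(A)-V(B)|,&p\le2.\end{cases}\tag{2.5}$$

By (2.5) and Korn's inequality, if $V(Du)$ is Hölder continuous in time with values in $L^2$, then so is $u$ with values in $W^{1,p}$.

**Lemma 4.** Let $m>2$ and $a,b,h_0>0$. Suppose that for every $h\in(0,h_0)$ one can write $z=z_1+z_2$ on $\Omega$ with $\|z_1\|_2\le Kh^a$ and $\|z_2\|_m\le Kh^{-b}$. Then

$$\|z\|_r\le CK\quad\text{for }\ 2\le r<r_*:=2+\frac{2a(m-2)}{2a+bm},$$

with $C$ independent of $z$ and $K$.

*Proof.* Take $K=1$. Chebyshev's inequality gives $|\{|z|>\lambda\}|\le C(h^{2a}\lambda^{-2}+h^{-bm}\lambda^{-m})$. For large $\lambda$, the choice $h=\lambda^{-(m-2)/(2a+bm)}$ bounds this by $C\lambda^{-r_*}$. ∎

We also use the standard fact, proved by mollifying in time, that solutions of (1.3) in $L^\infty_tH\cap L^p_tX$ with $F\in L^1_tL^2$ are continuous in $H$, and that their differences satisfy the energy identity.

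## 3. Proof of Theorem 2

### Step 1. A reverse Hölder inequality in time

Fix $F_0\in L^2$. Put $J(w)=\nu\int\Phi(Dw)-(F_0,w)$ on $X$, and $J=+\infty$ on $H\setminus X$. This functional is convex, lower semicontinuous and densely defined on $H$.

By [2, Chapter III], its gradient flow $v$ exists for any initial value in $H$. The flow lies in $C_tH\cap L^p_tX$ and solves (1.3) with force $F_0$. After the initial time, $v$ and $J(v)$ are locally Lipschitz, and $\frac d{dt}J(v)=-\|v_t\|^2$ almost everywhere.

Put $Z=\sqrt\nu\,V(Dv)$. By (2.1),

$$-\frac d{dt}\|v(t+h)-v(t)\|^2\approx\|Z(t+h)-Z(t)\|^2.\tag{3.1}$$

Integrate, divide by $h^2$ and let $h\to0$. This shows that $Z\in H^1_{\rm loc}$ in time, with values in $L^2$, and that

$$c\int_a^b\|Z_t\|^2\le\|v_t(a)\|^2-\|v_t(b)\|^2\qquad\text{for a.e. }a<b.\tag{3.2}$$

Now fix $h>0$ and set

$$m(t)=\frac1h\int_t^{t+h}\|v_t\|^2=\frac{J(v(t))-J(v(t+h))}h,\qquad e(t)=\frac{\|v(t+h)-v(t)\|^2}{h^2}.$$

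Jensen's inequality gives $e\le m$. For a bound in the other direction, consider

$$\mathcal B(t,s)=J(v(t))-J(v(s))+(v_t(s),v(t)-v(s)).$$

The equation at time $s$ and (2.3) give $0\le\mathcal B(t,s)\lesssim\|Z(t)-Z(s)\|^2$. Moreover,

$$\mathcal B(t,s)-\mathcal B(t+h,s)=h\,m(t)-(v_t(s),v(t+h)-v(t)).$$

Integrating over $s\in(t,t+h)$, we obtain

$$h^2(m(t)-e(t))\lesssim\int_t^{t+h}\|Z(s)-Z(t)\|^2\,ds.\tag{3.3}$$

Average (3.2) over $a\in(t,t+h)$ and $b\in(t+2h,t+3h)$. Then use $e\le m$, (3.3), and the upper bound in (3.1):

$$\begin{aligned}c\int_{t+h}^{t+2h}\|Z_t\|^2&\le m(t)-m(t+2h)\\ &\le[m(t)-e(t)]+[e(t)-e(t+2h)]\\ &\lesssim h^{-2}\int_t^{t+3h}\|Z(s)-Z(t)\|^2\,ds.\end{aligned}$$

Write $G_Z(I)=\int_I\|Z-Z_I\|^2$, and let $kI$ denote the concentric dilate of $I$. Given $I=(a,a+\ell)$, take $h=2\ell$ and average the last estimate over $t\in(a-3\ell,a-2\ell)$. For these $t$ we have $I\subset(t+h,t+2h)$ and $(t,t+3h)\subset7I$. Hence

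$$\int_I\|Z_t\|^2\lesssim|I|^{-2}G_Z(7I)\lesssim|I|^{-1}\Big(\int_{7I}\|Z_t\|\Big)^2\tag{3.4}$$

whenever $7I$ is compactly contained in the time interval of the flow.

Apply Gehring's lemma [11, Chapter V] to the scalar function $t\mapsto\|Z_t(t)\|$. Together with the first inequality in (3.4) and a covering argument, it gives an exponent $s_0=s_0(n,p,\Lambda)>2$ such that

$$\Big(\frac1{|I|}\int_{\frac12I}\|Z_t\|^{s_0}\Big)^{2/s_0}\lesssim|I|^{-3}G_Z(I)$$

on every interval $I$ where the flow is defined. Since $G_Z(\theta I)\le|\theta I|\big(\int_{\theta I}\|Z_t\|\big)^2$, Hölder's inequality yields

$$G_Z(\theta I)\lesssim\theta^{2\mu_0}G_Z(I),\qquad\mu_0=\tfrac32-\tfrac1{s_0}>1,\tag{3.5}$$

for $\theta\le\frac12$. For $\frac12<\theta\le1$ the estimate is trivial.

### Step 2. Iteration

Given $I\subset I_0$, let $v$ be the flow with force $F_I$ that equals $u$ at the left endpoint of $I$. The energy identity for $u-v$ gives

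$$\sup_I\|u-v\|^2+\int_I\|W-Z\|^2\lesssim\Big(\int_I\|F-F_I\|\Big)^2\le K^2|I|^{2\mu}.$$

Combining this with (3.5), we get

$$G_W(\theta I)\lesssim\theta^{2\mu_0}G_W(I)+K^2|I|^{2\mu}\qquad(0<\theta\le1).$$

Since $\mu<\mu_0$, the standard iteration lemma [11, Chapter III, Lemma 2.1] gives $G_W(I)\le CK^2|I|^{2\mu}$ for all $I$ in a fixed compact subinterval of $I_0$. Assertions 1 and 2 now follow from the Morrey and Hölder characterizations of Campanato spaces in one variable. Their proofs, by telescoping dyadic means, apply unchanged to Hilbert-valued functions.

### Step 3. The time derivative

Let $\mu>1$. Campanato's characterization gives $\|F(t)-F(s)\|\le CK|t-s|^{\mu-1}$. Put $z=u(t+h)-2u(t)+u(t-h)$. For a.e. $(t,h)$, the equation gives

$$\|z\|^2=\int_t^{t+h}\Big[(F(s)-F(s-h),z)-\nu\big(S(Du(s))-S(Du(s-h)),Dz\big)\Big]ds.$$

The matrix $Dz$ is a linear combination of the differences $Du(t')-Du(s)$ with $t'\in\{t-h,t,t+h\}$. Apply (2.4) with $B=Du(s)$, and then assertion 2. Locally in $I_0$, this gives

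$$\|z\|^2\le CKh^\mu\|z\|+CK^2h\cdot h^{2\mu-1}.$$

Thus $\|z\|\le CKh^\mu$, and by continuity this holds for all such $(t,h)$. Since $1<\mu<2$ and $\sup\|u\|\le K$, the second-difference characterization of $C^{1,\mu-1}$ gives assertion 3. ∎

## 4. Decay for the flat stationary problem

From now on $n=2$. Put $\nabla^\perp=(\partial_2,-\partial_1)$ and $L\psi=D\nabla^\perp\psi$, so that

$$(L\psi)_{11}=-(L\psi)_{22}=\partial_1\partial_2\psi,\qquad(L\psi)_{12}=\tfrac12(\partial_2^2-\partial_1^2)\psi.$$

The kernel of $L$ is $\mathcal N=\operatorname{span}\{1,x_1,x_2,|x|^2\}$. We treat two cases together.

- **Interior case.** Here $U_r=B_r$ and $\nabla'=\nabla$. The space $\mathcal Q$ consists of all trace-free symmetric matrices.
- **Boundary case.** Here $U_r=B_r\cap\{x_2>0\}$ and $\nabla'=\partial_1$. We take $\mathcal Q=\mathbb RM$, where $M=L(x_2^2)=e_1\otimes e_2+e_2\otimes e_1$. We require $\psi$ to be *clamped*, meaning that $\psi$ and $\nabla\psi$ vanish on $\{x_2=0\}$.

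Define the excess

$$\mathcal H_\psi(r)=\min_{Q\in\mathcal Q}\big\langle|V(L\psi)-V(Q)|^2\big\rangle_{U_r}.$$

**Proposition 5.** There is $\vartheta=\vartheta(p,\Lambda)\in(0,1)$ with the following property. If $\psi\in W^{2,p}(U_R)$ satisfies $\int S(L\psi):L\xi=0$ for all $\xi\in W_0^{2,p}(U_R)$, then $\mathcal H_\psi(\vartheta R)\le\frac14\mathcal H_\psi(R)$.

*Proof.* Write $\mathcal H=\mathcal H_\psi$ and $\mathcal T(r)=\int_{U_r}|\nabla'V(L\psi)|^2$. We show that $\mathcal T(r)<\infty$ for $r<R$, and that for some $\theta=\theta(p,\Lambda)<\frac12$ and all $r\le R$,

$$\mathcal T(r/2)\lesssim\mathcal H(r),\tag{4.1}$$

$$\mathcal T(r/2)^2\lesssim\mathcal H(r)\,[\mathcal T(3r/4)-\mathcal T(r/2)],\tag{4.2}$$

$$\mathcal H(\theta r)\le\tfrac12\mathcal H(r)+C\,\mathcal T(r/2).\tag{4.3}$$

No normal derivative of $V(L\psi)$ is estimated at the boundary.

**Step 1. Normalization.** In two dimensions these inequalities are scale invariant. We may therefore take $r=1$, and we may assume $\omega:=\mathcal H(1)>0$.

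Let $Q$ attain the minimum in $\mathcal H(1)$. Write $Q=L\psi_0$, where $\psi_0$ is a quadratic polynomial, clamped in the boundary case. Choose $\lambda>0$ with $\lambda^2(\lambda+\delta+|Q|)^{p-2}=\omega$, and set

$$\hat\psi=\frac{\psi-\psi_0}\lambda,\qquad\hat S(A)=\frac\lambda\omega\big(S(Q+\lambda A)-S(Q)\big),\qquad\hat V(A)=\frac{V(Q+\lambda A)-V(Q)}{\sqrt\omega}.$$

Then $\hat\psi$ solves the equation with $\hat S$ in place of $S$. Computing $\mathcal H$ and $\mathcal T$ from $\hat V(L\hat\psi)$ divides both by $\omega$. We do so in Steps 2 and 3, so that $\mathcal H(1)=1$. Put

$$a=\frac{\delta+|Q|}\lambda,\qquad k(t)=\Big(\frac{a+t}{a+1}\Big)^{p-2},\qquad\varphi(t)=\int_0^tk(s)s\,ds=\omega^{-1}\varphi_{\delta+|Q|}(\lambda t).$$

Then $\varphi(t)\approx k(t)t^2$, $\varphi(1)\approx1$, and $\varphi(t)\gtrsim t^{\min(p,2)}$ for $t\ge1$. From (2.1) and (2.2),

$$\begin{gathered}(\hat S(A)-\hat S(B)):(A-B)\approx|\hat V(A)-\hat V(B)|^2,\qquad\varphi^*(|\hat S(A)|)\lesssim\varphi(|A|)\approx|\hat V(A)|^2,\\ \varphi(|A-B|)+\varphi^*(|\hat S(A)-\hat S(B)|)\le C_\varepsilon|\hat V(A)-\hat V(B)|^2+\varepsilon\varphi(|B|).\end{gathered}\tag{4.4}$$

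Since $\delta+|Q+\lambda A|+|Q+\lambda B|\le2\lambda(a+|A|+|B|)$, we also have

$$\begin{aligned}|\hat S(A)-\hat S(B)|&\lesssim k(|A|+|B|)^{1/2}|\hat V(A)-\hat V(B)|&&(p\ge2),\\ k(|A|+|B|)^{1/2}|A-B|&\lesssim|\hat V(A)-\hat V(B)|&&(p<2).\end{aligned}\tag{4.5}$$

Let $\|\cdot\|_\varphi$ denote the Luxemburg norm. On a fixed disc, annulus, half-disc or half-annulus $U$, the Korn and Poincaré inequalities in Orlicz spaces [7, Section 6] give

$$\min_{P\in\mathcal N}\|z-P\|_{W^{2,\varphi}(U)}\lesssim\|Lz\|_{L^\varphi(U)}.\tag{4.6}$$

The constant depends on $\varphi$ only through the $\Delta_2$ constants of $\varphi$ and $\varphi^*$, so it is uniform in $a$. If $z$ and $\nabla z$ vanish on a fixed boundary arc, one may take $P=0$. Indeed, the $W^{1,1}$ trace inequality then controls $P$ and $\nabla P$ on that arc, and these traces determine $P\in\mathcal N$.

Write $E=L\hat\psi$, $\Sigma=\hat S(E)$ and $Y=\hat V(E)$. In the interior case, subtract a suitable element of $\mathcal N$ from $\hat\psi$. In both cases we then have, on $U_1$,

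$$\|\hat\psi\|_{W^{2,\varphi}}+\|\Sigma\|_{\varphi^*}\lesssim1.\tag{4.7}$$

**Step 2. Proof of (4.1) and (4.2).** Let $\tau_hz=z(\cdot+he_i)-z$ and $d_h=\tau_h/h$, where $i=1$ in the boundary case and $i\in\{1,2\}$ otherwise. Take $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$, and let $|h|$ be small. Constants in this step may depend on $\eta$.

Put $z=d_h\hat\psi-P$ with $P\in\mathcal N$, and $P=0$ in the boundary case. Testing with $d_{-h}(\eta^4z)$ gives

$$\|\eta^2d_hY\|_2^2\lesssim\Big|\int d_h\Sigma:\Xi\Big|,\qquad\Xi=L(\eta^4z)-\eta^4Lz.\tag{4.8}$$

The field $\Xi$ vanishes outside $\operatorname{supp}\nabla\eta$, and

$$|\Xi|\lesssim\eta^2(|z|+|\nabla z|),\qquad|\nabla\Xi|\lesssim\eta^3|\nabla^2z|+|\nabla z|+|z|.$$

When $P=0$, (4.7) bounds $z$ and $\nabla z$ in $L^\varphi(U_1\cap\operatorname{supp}\eta)$.

*Case $p\ge2$.* Take $P=0$. Monotonicity of $k$ gives $k(s)t^2\lesssim\varphi(s)+\varphi(t)$. So (4.5), (4.8) and Cauchy–Schwarz yield

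$$\|\eta^2d_hY\|_2^2\lesssim\|\eta^2d_hY\|_{L^2(U_1\cap\operatorname{supp}\nabla\eta)}.\tag{4.9}$$

*Case $p<2$.* Now monotonicity gives $\varphi(t)\lesssim k(s)t^2+\varphi(s)$. Let $0\le\zeta\le1$ be measurable and vanish within distance $|h|$ of $\partial B_1$. Apply this inequality with $s=|E|+|E(\cdot+he_i)|$ and $t=\zeta|d_hE|/\|\zeta d_hY\|_2$, and integrate. By (4.5),

$$\|\zeta d_hE\|_\varphi\lesssim\|\zeta d_hY\|_2.\tag{4.10}$$

Moving the difference quotient in (4.8) onto $\Xi$ and using (4.7), we get

$$\|\eta^2d_hY\|_2^2\lesssim\|\nabla\Xi\|_\varphi.\tag{4.11}$$

Take $P=0$. By (4.6) applied to $\eta^3z$, and by (4.10), the right side is $\lesssim1+\|\eta^3d_hY\|_2$.

In both cases $\|\eta^2d_hY\|_2\lesssim1$. This proves (4.1) and the finiteness of $\mathcal T(\rho)$ for all $\rho<1$.

Next fix $\eta\in C_c^\infty(B_{3/4})$ with $\eta=1$ on $B_{1/2}$, and let $\mathcal A=U_{3/4}\setminus\overline{U_{1/2}}$. We claim that

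$$\|d_hY\|^2_{L^2(U_{1/2})}\lesssim\|d_hY\|_{L^2(\mathcal A)}.$$

For $p\ge2$ this follows from (4.9). For $p<2$, choose $P$ by (4.6) on $\mathcal A$, keeping $P=0$ in the boundary case. Then (4.10) gives

$$\|\nabla\Xi\|_\varphi\lesssim\|z\|_{W^{2,\varphi}(\mathcal A)}\lesssim\|d_hE\|_{L^\varphi(\mathcal A)}\lesssim\|d_hY\|_{L^2(\mathcal A)},$$

and the claim follows from (4.11). Letting $h\to0$ proves (4.2).

**Step 3. Proof of (4.3).** In the interior case, (4.3) follows from Poincaré's inequality for any $\theta\le\frac12$, because $V$ maps $\mathcal Q$ onto itself.

In the boundary case we show that small tangential energy forces the flow to be close to a Poiseuille flow. Since $\mathcal H(\theta)\le\theta^{-2}$, it suffices to find $\theta$ and $\varepsilon_0$ such that $\mathcal T(\frac12)\le\varepsilon_0$ implies $\mathcal H(\theta)\le\frac12$. Below, $o(1)$ denotes a quantity that tends to zero with $\mathcal T(\frac12)$, at a rate depending only on $p$ and $\Lambda$.

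For $|h|\le\frac18$ we have $\|\tau_hY\|_{L^2(U_{3/8})}^2\le\mathcal T(\frac12)$. Also, $\tau_h\hat\psi$ is clamped. Hence (4.4), the $\Delta_2$ conditions and (4.6) give

$$\|\tau_h\hat\psi\|_{W^{2,\varphi}(U_{3/8})}+\|\tau_h\Sigma\|_{L^{\varphi^*}(U_{3/8})}=o(1)\quad\text{uniformly for }|h|\le\tfrac18.\tag{4.12}$$

The identity $E_{11}=8\,\tau_{1/8}\partial_2\hat\psi-8\int_0^{1/8}\tau_hE_{11}\,dh$ then shows that

$$\|E_{11}\|_{L^\varphi(U_{3/8})}=\|E_{22}\|_{L^\varphi(U_{3/8})}=o(1).\tag{4.13}$$

Let $\ell=\frac1{16}$ and $\Pi=(-\ell,\ell)\times(0,\ell)$. Fix $\chi\in C_c^\infty(-\ell,\ell)$ with $\int\chi=1$, and define functions of $x_2$ by

$$s=\int\Sigma_{12}\,\chi\,dx_1,\qquad s_1=\int(\Sigma_{11}-\Sigma_{22})\chi'\,dx_1,\qquad s_2=\int\Sigma_{12}\,\chi''\,dx_1.$$

Testing with $\chi(x_1)\zeta(x_2)$ gives $s''=s_1'+s_2$ on $(0,\ell)$.

For $x\in\Pi$ we have $s(x_2)-\Sigma_{12}(x)=\int\chi(x_1+h)\,\tau_h\Sigma_{12}(x)\,dh$. Since $\int\chi'=\int\chi''=0$, the functions $s_1$ and $s_2$ are likewise integrals of components of $\tau_h\Sigma$. So (4.12) gives

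$$\|\Sigma_{12}-s\|_{L^{\varphi^*}(\Pi)}+\|s_1\|_{L^1(0,\ell)}+\|s_2\|_{L^1(0,\ell)}=o(1).$$

Integrate the equation for $s$ twice, and use $\|s\|_{L^1}\lesssim1$. We find constants with $|c_0|+|c_1|\lesssim1$ such that

$$\|\Sigma_{12}-c_0-c_1x_2\|_{L^{\varphi^*}(\Pi)}=o(1).\tag{4.14}$$

The continuous function $b\mapsto\hat S_{12}(bM)$ satisfies $b\,\hat S_{12}(bM)\approx\varphi(|b|)$. It therefore takes the value $c_0$ at some $b$ with $|b|\lesssim1$.

Let $y=\langle|Y-\hat V(bM)|^2\rangle_{U_\theta}$, where $\theta<\ell$. By (4.4), $y\lesssim\langle(\Sigma-\hat S(bM)):(E-bM)\rangle_{U_\theta}$. Estimate the diagonal entries by (4.13) and the off-diagonal entries by (4.14), using Hölder's inequality and (4.7). This gives

$$y\le C\theta\,\langle|E-bM|\rangle_{U_\theta}+\theta^{-2}o(1)\le C\theta(1+y)+\theta^{-2}o(1).$$

The last step uses $|E-bM|\lesssim1+\varphi(|E|)\lesssim1+|Y-\hat V(bM)|^2$. Choosing first $\theta$ and then $\varepsilon_0$ small gives $\mathcal H(\theta)\le y\le\frac12$. This proves (4.3).

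**Step 4. Hole filling.** We finish with a variant of Widman's argument. Take $R=1$. The inequalities (4.1)–(4.3) are homogeneous in $(\mathcal H,\mathcal T)$, so we may assume $\mathcal H(1)=1$.

By (4.1), $\mathcal T\le C$ on $(0,\frac12]$. Iterating (4.3) then gives $\mathcal H\le C$ on $(0,1]$. By (4.2), the nonincreasing sequence $t_j=\mathcal T(2^{-j})$, $j\ge1$, satisfies $t_{j+1}^2\le C(t_j-t_{j+1})$. Summing gives $Nt_{N+1}^2\le C$.

Thus $\mathcal T(r)\to0$ as $r\to0$, at a rate depending only on $p$ and $\Lambda$. By (4.3), the same is true of $\mathcal H(\theta^j)$ as $j\to\infty$. Take $\vartheta=\theta^j$ with $j$ large. ∎

## 5. Proof of Theorem 3

Constants may now depend also on $q$ and $\Omega$. For $\lambda\ge1$, the stress $\lambda^{1-p}S(\lambda\,\cdot)$ satisfies (1.2) with $\delta/\lambda$ in place of $\delta$. Replacing $u$ by $u/\lambda$, we may therefore assume $\|g\|_q\le1$. Testing with $u$ gives $\|\nabla u\|_p\le C$.

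**Flattening.** Condition (1.2) is invariant under rotations. Near a boundary point, choose coordinates in which $\Omega=\{x_2>\gamma(x_1)\}$ and $\gamma(0)=\gamma'(0)=0$. The map $\Theta(x)=(x_1,x_2-\gamma(x_1))$ preserves area. Locally $u=\nabla^\perp(\psi\circ\Theta)$, where $\psi\in W^{2,p}(U_{r_0})$ is clamped and $r_0=r_0(\Omega)\le1$. On interior discs we take $\Theta$ to be the identity.

The chain rule gives $L(\xi\circ\Theta)=(L\xi+\mathcal R\xi)\circ\Theta$. Here $\mathcal R=0$ in the interior case, and in the boundary case $|\mathcal R\xi|\le C(r|\nabla^2\xi|+|\nabla\xi|)$ on $U_r$. Write $\|z\|_{p,r}=\langle|z|^p\rangle_{U_r}^{1/p}$. For clamped $\xi$, the Korn and Poincaré inequalities give

$$\|\mathcal R\xi\|_{p,r}\le Cr\|L\xi\|_{p,r}.\tag{5.1}$$

For some $\tilde g$ with $\|\tilde g\|_q\le C$, the equation becomes

$$\int S(L\psi+\mathcal R\psi):(L\xi+\mathcal R\xi)=\int\tilde g\cdot\nabla\xi\qquad(\xi\in W^{2,p}_0(U_r)).$$

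**Comparison.** Let $\psi_*$ minimize $\int_{U_r}\Phi(L\,\cdot)$ over $\psi+W_0^{2,p}(U_r)$. Put $\xi=\psi-\psi_*$ and $\Gamma=1+\|L\psi\|_{p,r}$. Minimality gives $\|L\xi\|_{p,r}\le C\Gamma$. By (2.1) and the two equations,

$$\|V(L\psi)-V(L\psi_*)\|_{2,r}^2\le C\Big\langle\big(S(L\psi)-S(L\psi+\mathcal R\psi)\big):L\xi-S(L\psi+\mathcal R\psi):\mathcal R\xi+\tilde g\cdot\nabla\xi\Big\rangle_{U_r}.$$

With $\kappa=\min(1,p-1)$, we have $|S(A)-S(B)|\le C(1+|A|+|B|)^{p-1-\kappa}|A-B|^\kappa$. By (5.1), the first two terms are therefore at most $Cr^\kappa\Gamma^p$. Sobolev's inequality gives $\|\nabla\xi\|_{2,r}\le Cr\Gamma$, so the third term is at most $Cr^{1-2/q}\Gamma$.

**Iteration.** Set

$$h(r)=\mathcal H_\psi(r)^{1/2},\qquad m(r)=1+\|V(L\psi)\|_{2,r},\qquad2\sigma=\min(\kappa,1-2/q).$$

Then $h\le m$ and $m(r)^2\approx\Gamma^p$. Proposition 5 applied to $\psi_*$, together with the triangle inequality, gives

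$$h(\vartheta r)\le\tfrac12h(r)+Cr^\sigma m(r),\qquad m(\vartheta r)\le m(r)+C_1h(r),$$

where $C_1=1+\vartheta^{-1}$. Hence $y=m+2C_1h$ satisfies $y(\vartheta r)\le(1+Cr^\sigma)y(r)$. The product $\prod_j(1+C\vartheta^{j\sigma})$ converges, so $m$ stays bounded along the iteration. Choose $\alpha\in(0,\sigma]$ with $\vartheta^\alpha>\frac12$. Iterating the inequality for $h$, we obtain

$$m(\rho)\le Cm(r),\qquad h(\rho)\le C(\rho/r)^\alpha\big(h(r)+r^\alpha m(r)\big)\qquad(0<\rho\le r).\tag{5.2}$$

**Conclusion.** At a boundary point $x_0$, apply (5.2) with $r=r_0$. By (2.1) and (5.1),

$$\|V(L\psi+\mathcal R\psi)-V(L\psi)\|_{2,\rho}^2\le C\rho.$$

So on $\Omega\cap B_\rho(x_0)$, the function $V(Du)$ has quadratic mean at most $C$ and quadratic mean oscillation at most $C\rho^\alpha$.

If $x\in\Omega$ is at small distance $d$ from the boundary, then $B_d(x)\subset\Omega\cap B_{2d}(x_0)$ for a nearest boundary point $x_0$. Thus $m(d)\le C$ and $h(d)\le Cd^\alpha$ at $x$, and we apply the interior form of (5.2) with $r=d$. At all other points, and on the torus, we start from a fixed radius.

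It follows that $V(Du)$ has mean oscillation at most $C\rho^\alpha$ on every disc $B_\rho\subset\Omega$. Since $\Omega$ is Lipschitz, $V(Du)\in C^\alpha(\overline\Omega)$. By (2.5) and (1.2), $Du$ and $S(Du)$ are Hölder continuous as well.

Finally, on each disc $B=B_\rho\subset\Omega$, the inequalities of Korn and Nečas give

$$\|\nabla u-\langle\nabla u\rangle_B\|_{L^2(B)}\le C\|Du-\langle Du\rangle_B\|_{L^2(B)},$$

$$\|\pi-\langle\pi\rangle_B\|_{L^2(B)}\le C\|S(Du)-\langle S(Du)\rangle_B\|_{L^2(B)}+C\rho\|g\|_{L^2(B)}.$$

Both $\nabla u$ and $\pi$ have mean zero on $\Omega$. Campanato's criterion therefore bounds them in $C^\alpha(\overline\Omega)$, after decreasing $\alpha$. Undoing the scaling completes the proof. ∎

## 6. Proof of Theorem 1

**Lemma 6.** Let $\Omega$ be as in (1.1), and let $u\in C_tH\cap L^p_tX$ solve (1.3) with $\nu=1$ on an open interval. If $F$ is locally Hölder continuous in time with values in $L^q$ for some $q>2$, then $u$ is regular on that interval.

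*Proof.* All statements are local in time. Theorem 2, with $\mu$ slightly above $1$, shows that $u$ is Hölder continuous into $W^{1,p}\subset L^{2p}$ and that $u_t\in C^{\mu-1}_tL^2$. Write

$$u_t(t)=\Big(u_t(t)-\frac{u(t+h)-u(t)}h\Big)+\frac{u(t+h)-u(t)}h.\tag{6.1}$$

The first term is $O(h^{\mu-1})$ in $L^2$, and the second is $O(h^{-1})$ in $L^{2p}$. By Lemma 4, $u_t$ is bounded in $L^r$ for some $r\in(2,q]$.

Apply Theorem 3 on each time slice with $g=F-u_t$. It bounds $\nabla u$ and $\pi$ in $C^\alpha(\overline\Omega)$, uniformly in time. Since $\nabla u$ is also Hölder continuous in time into $L^p$, interpolation makes it Hölder continuous in space and time. The same argument applies to $\pi$, because

$$\|\pi(t)-\pi(s)\|\le C\|S(Du(t))-S(Du(s))\|+C\|g(t)-g(s)\|.\qquad∎$$

Part (c) is Lemma 6 with $F=f$.

### Proof of (a)

Existence for $p>2$ is classical, by monotonicity and compactness [15, Chapter 2, §5]. Let $u$ be any weak solution. We may assume $q\le p$.

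**Regularity.** Fix $t_0\in(0,T)$ and put $\tau=\min(t_0,T-t_0)$. For $|s|<1$, define

$$\tilde u(s)=u(t_0+\tau s),\qquad U=\tau^{1/p}\tilde u.$$

Then $\tilde u$ solves (1.3) with $\nu=\tau$ and

$$F(s)=\tau f(t_0+\tau s)-\tau^{1-2/p}\,U\cdot\nabla U.$$

The constants below may depend on the data and on the energy norms of $u$, but not on $t_0$.

For $W=\sqrt\tau\,V(D\tilde u)$ we have $\sup\|\tilde u\|+\int_{-1}^1\|W\|^2ds\le C$. By (2.5) and Korn's inequality,

$$\|U(s)\|_{W^{1,p}}^p\le C\|W(s)\|^2,\qquad\|U(s)-U(s')\|_{W^{1,p}}^p\le C\|W(s)-W(s')\|^2.\tag{6.2}$$

Since $W^{1,p}\subset L^\infty$, it follows that $\|F\|_q\le C(1+\|W\|^{4/p})$. Hölder's inequality then gives

$$\int_I\|F\|\,ds\le C|I|^\mu\tag{6.3}$$

with $\mu=\frac34\,2^{-j}$, where $j$ is chosen so that $\mu\le1-2/p$.

Suppose (6.3) holds on some interval with $\mu<\frac12$. By Theorem 2(1), on any smaller interval we have

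$$\int_I\|F\|\le C\int_I(1+\|W\|^2)\le C|I|^{2\mu}.$$

After $j$ such steps, (6.3) holds with $\mu=\frac34$ on $(-\frac34,\frac34)$. Theorem 2(2) now bounds $W$ in $C^{1/4}([-\frac12,\frac12];L^2)$. By (6.2), $F$ is bounded in $C^{\beta'}([-\frac12,\frac12];L^q)$, with $\beta'=\min(\beta,\frac1{2p})$. Since $t_0$ is arbitrary, Lemma 6 shows that $u$ is regular.

**Uniqueness.** Theorem 2(3) bounds $\tilde u_s$ in a Hölder space with values in $L^2$ on $[-\frac14,\frac14]$, uniformly in $t_0$. On that interval $\|\tilde u\|_\infty\le C\tau^{-1/p}$, by (6.2). The splitting (6.1) and Lemma 4 therefore give $\|\tilde u_s(0)\|_r\le C\tau^{-1/p}$ for a fixed $r\in(2,q]$.

The force in the stationary equation at time $t_0$ is $g=\tau^{-1}(F(0)-\tilde u_s(0))$. It satisfies

$$\|g\|_2\le C\tau^{-1},\qquad\|g\|_r\le C\tau^{-1-1/p}.$$

Fix $\varepsilon\in(0,p-2)$. By interpolation, $\|g\|_{r_\varepsilon}\le C\tau^{-1-\varepsilon}$ for some $r_\varepsilon>2$. Theorem 3 gives

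$$\|\nabla u(t_0)\|_\infty\le C\min(t_0,T-t_0)^{-(1+\varepsilon)/(p-1)},$$

which is integrable over $(0,T)$.

If $w$ is the difference between $u$ and another weak solution with the same data, monotonicity of $S$ gives $\frac d{dt}\|w\|^2\le2\|\nabla u\|_\infty\|w\|^2$. By Gronwall's lemma, $w=0$. ∎

### Proof of (b)

**Existence.** Let $u^N$ be the Fourier–Galerkin approximations, and test with $-\Delta u^N$. On $\mathbb T^2$ we have $(u^N\cdot\nabla u^N,\Delta u^N)=0$. Writing $\Delta$ as a limit of second differences and using (2.1), we obtain

$$\tfrac12\tfrac d{dt}\|\nabla u^N\|^2+c\|\nabla V(Du^N)\|^2\le\|\nabla f\|\,\|\nabla u^N\|.$$

So $u^N$ is bounded in $L^\infty_tH^1$, and $V(Du^N)$ is bounded in $L^2_tH^1$. By (2.5) and Korn's inequality, $u^N$ is bounded in $L^2_tW^{2,p}$. The equation bounds $u^N_t$ in $L^\infty_tH^{-1}$. By the Aubin–Lions lemma, a subsequence converges in $L^2_tH^1$ to a weak solution with

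$$u\in L^\infty(0,T;H^1),\qquad V(Du)\in L^2(0,T;H^1).$$

Recall that $|A|\le C(1+|V(A)|^{2/p})$ and that $\|z\|_m\le C\sqrt m\,\|z\|_{H^1}$ for $m\ge2$. Hence

$$\|Du(t)\|_m\le Cm\,\kappa(t),\qquad\kappa:=1+\|V(Du)\|^2_{H^1}\in L^1(0,T).\tag{6.4}$$

**Uniqueness.** We use Yudovich's argument [18]. Let $w$ be the difference between $u$ and another solution in $L^\infty_tH^1$, and put $y=\|w\|^2$. Since $w$ is bounded in $L^4$, (6.4) and Hölder's inequality give $y'\le Cm\kappa\,y^{1-2/m}$. If $y(t_1)=0$, then

$$y(t)\le\Big(2C\int_{t_1}^t\kappa\Big)^{m/2}.$$

Letting $m\to\infty$ on successive short intervals gives $y=0$.

**Regularity.** By (6.4) and Korn's inequality, $\nabla u\in L^\infty_tL^2\cap L^1_tL^4$. So for each $s<\infty$ there is $r>2$ with $\nabla u\in L^s_tL^r$. Also $u\in L^\infty_tL^m$ for every $m<\infty$. Hence $F=f-u\cdot\nabla u$ belongs to $L^s_tL^2$ for every $s<\infty$.

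Theorem 2(2), with $\mu=1-1/s$, now gives $V(Du)\in C^a_tL^2$ for every $a<\frac12$. This and the remaining statements are local in time.

Split $V(Du(t))$ into its mean over $(t,t+h)$ and a remainder. The remainder is $O(h^a)$ in $L^2$. The mean is $O(h^{-1/2})$ in $H^1$, and hence in every $L^m$ with $m<\infty$. Lemma 4, with $a$ close to $\frac12$ and $m$ large, gives $V(Du)\in L^\infty_tL^r$ for every $r<4$. Therefore $\nabla u\in L^\infty_tL^r$ for every $r<2p$.

We also know that $u$ is Hölder continuous into $W^{1,p}$. Since $2<p+1<2p$, interpolation shows that $u$ is Hölder continuous into $W^{1,p+1}\subset L^\infty$. Thus $F$ is Hölder continuous into $L^{\min(q,p+1)}$, and Lemma 6 shows that $u$ is regular. ∎

**Remark.** For linear uniformly parabolic systems with measurable coefficients, Hölder continuity in time with values in Lebesgue spaces was proved in [1]. Theorem 2(3) is an analogue for $u_t$, whose linearized equation has no uniform ellipticity bounds. Interior estimates for $u_t$ for nondegenerate symmetric $p$-Laplace systems are in [3]. For fluids, Serrin's example [9] shows that Theorem 2(3) has no spatially local version without information on the pressure.

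## References

1. P. Auscher, S. Bortz, M. Egert, O. Saari, On regularity of weak solutions to linear parabolic systems with measurable coefficients, *J. Math. Pures Appl.* 121 (2019).
2. H. Brezis, *Opérateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert*, North-Holland, 1973.
3. J. Burczak, P. Kaplický, Evolutionary, symmetric $p$-Laplacian. Interior regularity of time derivatives and its consequences, arXiv:1509.07742.
4. L. Diening, F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, *Forum Math.* 20 (2008).
5. L. Diening, P. Kaplický, S. Schwarzacher, Campanato estimates for the generalized Stokes system, arXiv:1211.3893.
6. L. Diening, C. Kreuzer, Linear convergence of an adaptive finite element method for the $p$-Laplacian equation, *SIAM J. Numer. Anal.* 46 (2008).
7. L. Diening, M. Růžička, K. Schumacher, A decomposition technique for John domains, *Ann. Acad. Sci. Fenn. Math.* 35 (2010).
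8. R. Dong, D. Li, Interior pointwise $C^{1,\alpha}$ estimates for Stokes systems in divergence form, arXiv:2304.03529.
9. J. Serrin, On the interior regularity of weak solutions of the Navier–Stokes equations, *Arch. Rational Mech. Anal.* 9 (1962).
10. J. Frehse, S. Schwarzacher, On regularity of the time derivative for degenerate parabolic systems, arXiv:1501.04876.
11. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton University Press, 1983.
12. P. Kaplický, Regularity of flows of a non-Newtonian fluid subject to Dirichlet boundary conditions, *Z. Anal. Anwendungen* 24 (2005), 467–486.
13. P. Kaplický, J. Málek, J. Stará, $C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions: stationary Dirichlet problem, *Zap. Nauchn. Sem. POMI* 259 (1999).
14. P. Kaplický, J. Málek, J. Stará, Global-in-time Hölder continuity of the velocity gradients for fluids with shear-dependent viscosities, *NoDEA* 9 (2002).
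15. J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
16. J. Nečas, V. Šverák, On regularity of solutions of nonlinear parabolic systems, *Ann. Scuola Norm. Sup. Pisa* 18 (1991).
17. J. Tichý, Regularity of planar flows for shear-thickening fluids under perfect slip boundary conditions, *Electron. J. Differential Equations* 2014, No. 70.
18. V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, *Zh. Vychisl. Mat. Mat. Fiz.* 3 (1963).
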